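\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem*{theor*}{Theorem}
\newtheorem{conj}[theor]{Conjecture}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{Problem}[theor]{Problem}

\def\R{{\mathbb R}}
\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\Event{{\mathcal E}}
\def\A{{\mathcal A}}
\def\W{{\mathcal W}}
\def\rank{{\rm rank}\,}
\def\Id{{\rm Id}}

\title{Normality of discrete random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\xi$ be a non-constant real random variable with finite support, and let $M_n$ be an
$n\times n$ matrix filled with independent copies of $\xi$. We prove that
\begin{align*}
\Prob\big\{\mbox{$M_n$ is normal}\big\}&=(1+o(1))\,\Prob\big\{\mbox{$M_n$ is symmetric}\big\}\\
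&=(1+o(1))\Big(\sum_a\Prob\{\xi=a\}^2\Big)^{n(n-1)/2}.
\end{align*}
For random signs this confirms, in a stronger form, the conjecture of Deneanu and Vu that the
probability of normality is $2^{-(1/2+o(1))n^2}$. We also expand the error term to any
exponential order.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

When a random matrix with discrete entries satisfies an exact algebraic condition, one expects
that it does so for the simplest available reason. The best studied example is singularity.
For matrices of independent random signs, Koml\'os \cite{Komlos} showed that singularity is
unlikely, Kahn, Koml\'os and Szemer\'edi \cite{KKS} obtained an exponential bound, and
Tikhomirov \cite{T} found the base of the exponent. Litvak and Tikhomirov \cite{LT} reached the
precision $1+o(1)$ for sparse Bernoulli matrices, where the simplest reason is a zero row or
column. Results of the same precision are now known for non-uniform finitely supported
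distributions \cite{JSS} and, by the recent work of Hu, Song and Wu \cite{HSW}, for random signs.

This paper is concerned with another basic condition. A real matrix $M$ is {\it normal} if
$MM^\top=M^\top M$ or, equivalently, if it has an orthonormal basis of complex eigenvectors.
Whereas singularity is a single equation, normality is a system of about $n^2/2$ quadratic
equations, and each entry takes part in about $2n$ of them. Deneanu and Vu asked how likely a
random matrix is to solve this system, and proved the following.

\begin{theor*}[Normality of sign matrices, \cite{DV}]
If the entries of the $n\times n$ matrix $B_n$ are independent and uniform on $\{-1,1\}$, then
$$
2^{-(0.5+o(1))n^2}\leq\Prob\big\{\mbox{$B_n$ is normal}\big\}\leq 2^{-(0.302+o(1))n^2}.
$$
\end{theor*}

The lower bound comes from symmetric matrices. The upper bound is obtained by exposing rows and
columns in turn and tracking the ranks of the resulting linear systems. Ferber, Jain and Zhao
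\cite{FJZ} improved the exponent by a small constant, using an inequality of Hal\'asz type. We
are not aware of further progress on the following conjecture from \cite{DV} (see also the survey
\cite{Vu}).

\begin{conj}[Deneanu--Vu]\label{conj}
One has $\Prob\{\mbox{$B_n$ is normal}\}=2^{-(1/2+o(1))n^2}$.
\end{conj}

The conjecture leaves a factor $2^{o(n^2)}$ undetermined, and it does not say what a typical
normal matrix looks like. We prove it, remove this factor, and treat all finitely supported
distributions. Throughout the paper we assume that
\begin{equation}\tag{{\bf A}}\label{eq:A}
\begin{gathered}
\mbox{$\xi$ is a fixed non-constant real random variable with finite support $\Omega$,}\\
\mbox{and the entries of the $n\times n$ matrix $M_n$ are independent copies of $\xi$.}
\end{gathered}
\end{equation}
We write
$$
p(a):=\Prob\{\xi=a\},\qquad \kappa:=\sum_{a}p(a)^2,\qquad
\pi_n:=\Prob\{\mbox{$M_n$ is symmetric}\}=\kappa^{n(n-1)/2}.
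$$

\begin{theor}\label{th:main}
Under \eqref{eq:A}, there is $c>0$ depending only on the law of $\xi$ such that
$$
\Prob\big\{\mbox{$M_n$ is normal}\big\}=\big(1+O(e^{-cn})\big)\,\kappa^{n(n-1)/2}.
$$
For random signs there is an absolute constant $\theta\in(0,1/4)$ such that
$$
\Prob\big\{\mbox{$B_n$ is normal}\big\}
=2^{-n(n-1)/2}\bigg(1+\frac{2}{2^{n}}+\frac{36\binom n4+16\binom n3}{4^{n}}+O(\theta^n)\bigg).
$$
\end{theor}

In the last formula, the second term counts the matrices $\pm\Id+K$ with $K$ skew-symmetric, and
the third counts matrices which are symmetric outside a $4\times4$ or a $3\times 3$ block. All
further terms have a similar origin. Let us call a matrix $M$ {\it $s$-local} if $M-M^\top$ has at
most $s$ non-zero rows, or if $M+M^\top-2\lambda\,\Id$ has at most $s$ non-zero rows for some
$\lambda\in\R$.

\begin{theor}\label{th:local}
Under \eqref{eq:A}, for every $R\geq1$ there is an integer $s$ such that, for all large $n$,
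$$
\Prob\big\{\mbox{$M_n$ is normal and not $s$-local}\big\}\leq e^{-Rn}\,\pi_n.
$$
Consequently, there are finitely many polynomials $P_j$ and numbers $\rho_j\in(0,1)$ such that
$$
\Prob\big\{\mbox{$M_n$ is normal}\big\}=\pi_n\Big(1+\sum_jP_j(n)\rho_j^n+O(e^{-Rn})\Big).
$$
\end{theor}

The terms of the expansion are given explicitly in Lemma~\ref{l:local}.

For $0/1$ entries the result has a combinatorial meaning. The adjacency matrix of a directed graph,
with loops allowed, is normal exactly when any two vertices, distinct or not, have as many common
out-neighbours as common in-neighbours. By Theorem~\ref{th:main}, in almost all such digraphs
every edge is accompanied by its reverse.

Section~\ref{s:overview} describes the argument and its sources, and states three intermediate
theorems. Section~\ref{s:prelim} contains the tools. The two halves of the proof, which deal with
unstructured and structured matrices, occupy Sections~\ref{s:unstr} and~\ref{s:str} and can be
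read in either order. They are put together in Section~\ref{s:main}. We close with two problems
in Section~\ref{s:open}.

\section{Overview of the proof}\label{s:overview}

We follow Litvak and Tikhomirov \cite{LT} in seeking sharp asymptotics, and our division into cases resembles theirs.
In that work, a potential null vector either has anti-concentration far better than the critical
value, or lies in a family small enough for a union bound, or is essentially supported on one
coordinate. The first two cases are dismissed with a wide margin, and the last one gives the main
term. The gain in anti-concentration comes from grouping the coordinates into disjoint blocks.

Here the role of the null vector is played by a matrix. Write
$$
M_n=S+K,\qquad S:=\tfrac12(M_n+M_n^\top),\qquad K:=\tfrac12(M_n-M_n^\top).
$$
Since $M_nM_n^\top-M_n^\top M_n=2(KS-SK)$, the matrix $M_n$ is normal if and only if $S$ and $K$
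commute. Once one of the two parts is fixed, this is a linear condition on the other. We measure
its strength by
$$
r(X):=\begin{cases}\rank X,&\mbox{if $X$ is skew-symmetric},\\
\min_{\lambda\in\R}\rank(X-\lambda\,\Id),&\mbox{if $X$ is symmetric}.\end{cases}
$$
Given a small $\delta>0$, we call $M_n$ {\it structured} if $\min(r(S),r(K))\leq\delta n$, and
{\it unstructured} otherwise.

\subsection{Orthogonal random vectors and unstructured matrices}\label{ss:over1}

Let $\A:=\Omega^2\subset\R^2$. For $z=(z^1,z^2)$ and $w=(w^1,w^2)$ in $\R^2$, and for
$x,y\in\A^n$, set
$$
b(z,w):=z^1w^1-z^2w^2,\qquad [x,y]:=\sum_{k=1}^nb(x_k,y_k).
$$
For subspaces of $\R^2$, the symbol $\perp$ always refers to the non-degenerate form $b$. We merge
the $i$-th row and the $i$-th column of a matrix $M$ into one vector
$$
Z_i=(Z_{ik})_{k\leq n}\in\A^n,\qquad Z_{ik}:=(M_{ik},M_{ki}).
$$
Then $M$ is normal if and only if $[Z_i,Z_j]=0$ for all $i,j\leq n$.

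After conditioning on normality, the coordinates of $Z_i$ may depend on each other in an arbitrary
way, so we need an anti-concentration inequality which assumes no independence. Put
$\eta:=1/\ln n$, and let $n$ be so large that $\eta\leq1/|\A|$. For a probability measure $\alpha$
on $\A$, call a point $z$ {\it likely} if $\alpha(z)\geq\eta$. Let $F(\alpha)$ be the affine hull
of the likely points, and let $U(\alpha)$ be the linear subspace parallel to $F(\alpha)$. For a
random vector $x$ in $\A^n$, let
\begin{align*}
\alpha^+_k(x)&:=\mbox{the conditional law of $x_k$ given $x_1,\dots,x_{k-1}$},\\
\alpha^-_k(x)&:=\mbox{the conditional law of $x_k$ given $x_{k+1},\dots,x_n$}.
\end{align*}
Once the law of $x$ is fixed, these measures are functions of $x$. The next theorem says that two
weakly dependent vectors can be orthogonal only if they fluctuate in orthogonal directions in
almost every coordinate. Here $I(x;y)$ is the mutual information.

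\begin{theor}[Coordinatewise orthogonality]\label{th:orth}
Let $n$ be large enough in terms of $|\Omega|$, and let $x,y$ be jointly distributed random
vectors in $\A^n$ with $[x,y]=0$ almost surely. Then
$$
\frac1n\sum_{k=1}^n\Prob\big\{U(\alpha_k^+(x))\not\perp U(\alpha_k^-(y))\big\}
\leq\frac{3I(x;y)+4}{\ln n}.
$$
\end{theor}

The closest earlier result is due to Rao and Yehudayoff \cite{RY}. They proved that if $x,y$ are
independent and uniform on sets $A,A'\subset\{-1,1\}^n$ with $|A||A'|\geq2^{(1+\varepsilon)n}$,
then all atoms of $\langle x,y\rangle$ are $O_\varepsilon(n^{-1/2})$. The idea of revealing the
two vectors in opposite orders appears in their Fourier-analytic proof, and earlier in information
complexity \cite{BBCR}. Our proof uses entropy instead, and identifies the obstruction in each
coordinate.

We make the vectors $Z_i$ weakly dependent by fixing $o(n)$ of them, a standard device known as
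pinning or correlation rounding \cite{Mon,RT}. Theorem~\ref{th:orth} then bounds the entropy of a
typical $Z_i$, and Shearer's inequality \cite{CGFS} gives Conjecture~\ref{conj}. An analysis of the
case of near equality yields the following stronger fact.

\begin{theor}\label{th:unstr}
For every $\delta>0$ there is $c>0$ such that, for all large $n$,
$$
\Prob\big\{\mbox{$M_n$ is normal},\ r(S)>\delta n,\ r(K)>\delta n\big\}\leq e^{-cn^2}\pi_n.
$$
\end{theor}

\subsection{Blocks of columns and structured matrices}

Suppose that $K$ has a small rank $r$. The plain bounds are $e^{Crn}$ for the number of such
matrices and $e^{-crn}$ for the probability that $S$ commutes with one of them, and the constants
do not match. We therefore split off $L$ disjoint blocks of independent columns of $K$, and look
at the size $r'$ of the last block. The number of matrices is essentially $e^{Cr'n}$, with $C$
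independent of $L$. On the other hand, the blocks reduce the probability to $e^{-R'r'n}$, where
$R'\to\infty$ as $L\to\infty$. Only the case of bounded $r$ and $r'=0$ survives, and then $K$ has
bounded support. The same argument applies to $S$.

\begin{theor}\label{th:str}
For every $R\geq1$ there are $\delta>0$ and an integer $s$ such that, for all large $n$,
$$
\Prob\big\{\mbox{$M_n$ is normal and not $s$-local},\ \min(r(S),r(K))\leq\delta n\big\}
\leq e^{-Rn}\pi_n.
$$
\end{theor}

As our equations are exact, we do not need the small ball estimates of \cite{LT}. The block
inequality that we use, Lemma~\ref{l:anti}(ii), goes back to Hal\'asz \cite{Hal}. A version of it
for signs was applied to normal matrices in \cite{FJZ}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation and entropy}

Constants, including those implicit in $O(\cdot)$, may depend on the law of $\xi$. We write
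$[n]=\{1,\dots,n\}$, and $x_{<k}=(x_1,\dots,x_{k-1})$, with $x_{>k}$ and $x_{\leq k}$ defined
likewise. The submatrix of $X$ with rows in $I$ and columns in $J$ is $X[I,J]$. Set
$$
q(a):=p(a)^2/\kappa,\qquad \beta:=\max_aq(a).
$$
Thus $q$ is the law of an off-diagonal entry of $M_n$ conditioned on symmetry. We have $\beta<1$
because $|\Omega|\geq2$, and $\max_ap(a)\leq\beta$ because $\kappa\leq\max_ap(a)$.

Entropy $H$, relative entropy $D$ and mutual information $I$ are taken with natural logarithms.
Besides the chain rules, we use the following standard facts \cite{CT}. For probability measures
$\alpha,\alpha'$ on a finite set and an event $E$, Pinsker's inequality and the data processing
inequality give
\begin{equation}\label{eq:info}
\|\alpha-\alpha'\|_1^2\leq2D(\alpha\|\alpha'),\qquad
\alpha(E)\ln\frac1{\alpha'(E)}\leq D(\alpha\|\alpha')+\ln2.
\end{equation}
If $\alpha$ and $\alpha'$ are the conditional laws of one random variable with respect to a finer
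and a coarser $\sigma$-field, then
\begin{equation}\label{eq:nested}
\Exp H(\alpha')-\Exp H(\alpha)=\Exp D(\alpha\|\alpha').
\end{equation}

\subsection{Fixing one part of the matrix}

For $t\in\R$, define measures on $\R$ by
$$
w_t^+(x):=p(x+t)p(x-t)/\kappa,\qquad w_t^-(x):=p(t+x)p(t-x)/\kappa.
$$
Let $\W$ consist of these measures and $p$. This family is finite. Each of its members has total
mass at most one, by the Cauchy--Schwarz inequality, and has all atoms at most $\beta$.

For a skew-symmetric $X$, let $w_X$ be the product measure on symmetric matrices with the factor
$w^+_{X_{ij}}$ at each position $i<j$ and the factor $p$ at each diagonal position. For a symmetric
$X$, let $w_X$ be the product measure on skew-symmetric matrices with the factors $w^-_{X_{ij}}$,
$i<j$. (For $X=0$ the context indicates which is meant.) Since
$(M_{ij},M_{ji})=(S_{ij}+K_{ij},S_{ij}-K_{ij})$, we have, in the respective cases,
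\begin{equation}\label{eq:fix}
\left.\begin{array}{l}\Prob\{\mbox{$M_n$ is normal},\ K=X\}\\[2pt]
\Prob\{\mbox{$M_n$ is normal},\ S=X\}\end{array}\right\}\leq\pi_n\,w_X\{Y:\ XY=YX\}.
\end{equation}

\subsection{Anti-concentration for linear systems}

The first part of the next lemma is a weighted form of an observation of Odlyzko \cite{Od}.

\begin{lemma}\label{l:anti}
Let $w=w_1\otimes\dots\otimes w_m$ with $w_j\in\W$, let $V$ be a real matrix with columns
$v_1,\dots,v_m$, and let $u$ be a vector.
\begin{itemize}
\item[(i)] We have $w\{x:Vx=u\}\leq\beta^{\rank V}$.
\item[(ii)] For every $\gamma>0$ there is an integer $L\geq2$, depending only on $\gamma$ and
$\W$, such that the following holds. If there are $L$ disjoint sets of $r'$ indices, each of which
indexes linearly independent columns, then $w\{x:Vx=u\}\leq\gamma^{r'}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), choose a basis among the columns. The coordinates of a solution outside the basis
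determine those in the basis.

For (ii), let $L$ be even and let $J_1,\dots,J_L$ be the sets. Write $\langle f\rangle$ for the
constant term of a trigonometric polynomial $f$ with real frequencies. It is the limit of the
averages of $f$ over growing cubes. Since $|\widehat w_j|\leq1$, H\"older's inequality gives
$$
w\{x:Vx=u\}=\Big\langle e^{-{\bf i}\,\zeta\cdot u}\prod_{j\leq m}\widehat w_j(\zeta\cdot v_j)\Big\rangle
\leq\prod_{l=1}^L\Big\langle\prod_{j\in J_l}|\widehat w_j(\zeta\cdot v_j)|^L\Big\rangle^{1/L},
$$
where the averages are over $\zeta$. The function $|\widehat w_j|^L$ is the Fourier transform of the
convolution $\sigma_j$ of $L/2$ copies of $w_j$ and $L/2$ copies of its reflection. As the vectors
$v_j$, $j\in J_l$, are independent, the $l$-th average equals $\prod_{j\in J_l}\sigma_j(\{0\})$.

It remains to see that $\sigma_j(\{0\})\to0$ as $L\to\infty$. This is clear if $w_j$ has mass less
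than one. Otherwise $w_j$ is a probability measure which is not a point mass, and
$\sigma_j(\{0\})$ is the probability that a non-degenerate random walk is at the origin at time
$L/2$, which tends to zero. The convergence is uniform because $\W$ is finite.
\end{proof}

\begin{lemma}\label{l:high}
If $X$ is symmetric or skew-symmetric, then $w_X\{Y:XY=YX\}\leq\beta^{\,r(X)n/4}$.
\end{lemma}

\begin{proof}
Let $r=r(X)$. By Lemma~\ref{l:anti}(i), it suffices to show that the solutions $Y$ form a subspace
of codimension at least $rn/4$.

Let $X$ be symmetric, with eigenspaces of dimensions $m_a\leq n-r$. A skew-symmetric $Y$ commutes
with $X$ exactly when it preserves them. The codimension is $\frac12\sum_am_a(n-m_a)\geq rn/2$.

Let $X$ be skew-symmetric. A symmetric $Y$ commuting with $X$ preserves $\ker X$ and its orthogonal
complement. On the latter it commutes with the orthogonal complex structure $X(-X^2)^{-1/2}$, so it
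is a Hermitian operator in complex dimension $r/2$. The codimension is therefore at least
$r(n-r)+r(r+1)/2-r^2/4\geq rn/4$.
\end{proof}

\subsection{The contribution of local matrices}

An $s$-local matrix is {\it of the first kind} if it satisfies the condition on $M-M^\top$, and
{\it of the second kind} if it satisfies the condition on $M+M^\top$. For a $t\times t$ matrix $X$
set $\rho(X):=q^{\otimes t}(\ker X)$. As $q=w_0^+$, Lemma~\ref{l:anti}(i) gives
$\rho(X)\leq\beta^{\rank X}$.

\begin{lemma}\label{l:local}
Fix $s$. There is $c>0$ such that
$$
\Prob\{\mbox{$M_n$ is normal and $s$-local}\}=\pi_n\big(\Sigma_1+\Sigma_2+O(e^{-cn^2})\big),
$$
where
$$
\Sigma_1=1+\sum_{t=1}^s\binom nt\kappa^{-\binom t2}\sum_A\Prob\{M_t=A\}\,\rho(A-A^\top)^{n-t}.
$$
If $\xi$ and $-\xi$ have different laws, then $\Sigma_2=0$. Otherwise
$$
\Sigma_2=\sum_{\lambda\in\Omega}\bigg(p(\lambda)^n+\sum_{t=1}^s\binom nt\kappa^{-\binom t2}
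\sum_A\Prob\{M_t=A\}\,\big(p(\lambda)\,\rho(A+A^\top-2\lambda\,\Id)\big)^{n-t}\bigg).
$$
The inner sums run over the normal matrices $A\in\Omega^{t\times t}$ for which the argument of
$\rho$ has no zero row.
\end{lemma}

\begin{proof}
Let $T$ be the set of indices of non-zero rows of $K$, let $t=|T|$, and let $A=M_n[T,T]$. The matrix
$K$ vanishes outside $T\times T$. Block multiplication shows that $SK=KS$ if and only if $A$ is
normal and every column of $M_n[T,T^c]$ lies in $\ker(A-A^\top)$. For given $T$ and normal $A$,
the probability of this configuration is
$$
\Prob\{M_t=A\}\,\big(\kappa^t\rho(A-A^\top)\big)^{n-t}\,\kappa^{\binom{n-t}2}.
$$
Since $t(n-t)+\binom{n-t}2=\binom n2-\binom t2$, the first kind contributes $\pi_n\Sigma_1$.

For the second kind and $n>2s$, the number $\lambda$ is unique and belongs to $\Omega$. Let $T$
index the non-zero rows of $S-\lambda\,\Id$. Outside $T\times T$ we have $M_{ii}=\lambda$, and
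$M_{ij}=-M_{ji}$ for $i\neq j$. The last equality has probability $\sum_ap(a)p(-a)$. If $\xi$ and
$-\xi$ have different laws, this is less than $\kappa$, and the second kind contributes
$O(e^{-cn^2})\pi_n$. Otherwise the computation above, with $S-\lambda\,\Id$ in place of $K$, gives
$\pi_n\Sigma_2$.

Finally, a matrix of both kinds has at most $2s^2$ non-zero off-diagonal entries. Since
$p(0)^2<\kappa$, this has probability $O(e^{-cn^2})\pi_n$.
\end{proof}

\section{Unstructured matrices}\label{s:unstr}

In this section we prove Theorems~\ref{th:orth} and~\ref{th:unstr}, in the notation of
Subsection~\ref{ss:over1}.

\subsection{Anti-concentration of the bilinear form}

Given the laws of $x$ and $y$, call an index $k$ {\it active} if
$U(\alpha_k^+(x))\not\perp U(\alpha_k^-(y))$, and let $N(x,y)$ be the number of active indices. We
start with independent vectors.

\begin{lemma}\label{l:indep}
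If $x$ and $y$ are independent random vectors in $\A^n$, then
$$
\Exp\big(N(x,y)\,{\bf 1}_{\{[x,y]=0\}}\big)\leq\frac{8|\A|}{\eta}\sqrt{n\ln(n+1)}.
$$
\end{lemma}

\begin{proof}
Fix $k$, and condition on $x_{<k}$ and $y_{>k}$. The vectors $x,y$ remain independent. The laws
$\alpha:=\alpha_k^+(x)$ of $x_k$ and $\alpha':=\alpha_k^-(y)$ of $y_k$ are now fixed, and so is
the answer to whether $k$ is active. The sum $Q:=\sum_{l>k}b(x_l,y_l)$ is a function of $x$ alone.

For $z$ with $\alpha(z)>0$ and $w\in\A$, let $\mu_{z,w}$ be the law of $b(z,w)+Q$ given $x_k=z$. Set
$$
\mu_w:=\sum_z\alpha(z)\mu_{z,w},\qquad
\iota_k:=\sum_{z,w}\alpha(z)\alpha'(w)D(\mu_{z,w}\|\mu_w),\qquad
\varepsilon:=\frac{\sqrt{2\iota_k}}\eta.
$$
By Pinsker's inequality,
\begin{equation}\label{eq:close}
\|\mu_{z,w}-\mu_w\|_1\leq\varepsilon\qquad\mbox{whenever $z$ is likely for $\alpha$ and $w$ is
likely for $\alpha'$}.
\end{equation}

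Suppose that $k$ is active. Then there are points $z,z'$ likely for $\alpha$ and points $w,w'$
likely for $\alpha'$ with $t:=b(z-z',w'-w)\neq0$. Let $T_a$ denote translation of measures by $a$.
We have $\mu_{z,w'}=T_{b(z,w'-w)}\mu_{z,w}$, and the same holds for $z'$. By \eqref{eq:close}, both
$T_{b(z,w'-w)}\mu_w$ and $T_{b(z',w'-w)}\mu_w$ are within $2\varepsilon$ of $\mu_{w'}$. Hence
$\|T_t\mu_w-\mu_w\|_1\leq4\varepsilon$. Since $\mu_w$ has finite support, for every $a\in\R$,
$$
\mu_w(a)=\sum_{j\geq0}\big(\mu_w(a+jt)-\mu_w(a+(j+1)t)\big)\leq4\varepsilon.
$$
If we also condition on $y_{\leq k}$ and on $x_k=v$, then the law of $[x,y]$ becomes a translate of
$\mu_{v,w}$. Therefore, by the inequalities of Pinsker and Jensen,
\begin{align*}
\Prob\big\{[x,y]=0\mid x_{<k},y_{>k}\big\}&\leq\sum_v\alpha(v)\max_a\mu_{v,w}(a)
\leq4\varepsilon+\sum_v\alpha(v)\|\mu_{v,w}-\mu_w\|_1\\
&\leq4\varepsilon+\sqrt{2\iota_k/\eta}\leq5\varepsilon.
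\end{align*}
We remove the conditioning and sum over $k$. By the Cauchy--Schwarz inequality,
$$
\Exp\big(N(x,y){\bf 1}_{\{[x,y]=0\}}\big)\leq\frac8\eta\sum_k\Exp\sqrt{\iota_k}
\leq\frac8\eta\Big(n\sum_k\Exp\,\iota_k\Big)^{1/2}.
$$

Given $x_{<k}$ and the whole of $y$, the variable $[x,y]$ differs from $b(x_k,y_k)+Q$ by a constant,
and the joint law of $(x_k,Q)$ does not depend on $y_{\leq k}$. Thus
$\Exp\,\iota_k=I(x_k;[x,y]\mid x_{<k},y)$. By the chain rule,
$$
\sum_k\Exp\,\iota_k=I(x;[x,y]\mid y)\leq H([x,y])\leq|\A|^2\ln(n+1).
$$
The last step holds because $[x,y]$ is determined by the number of times each element of $\A^2$
occurs among the pairs $(x_k,y_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:orth}]
The function $N$ depends only on the marginal laws of $x$ and $y$. Let
$E:=\{[x,y]=0,\ N(x,y)\geq n/\ln n\}$. By Lemma~\ref{l:indep} and Markov's inequality, the
probability of $E$ under the product of the marginals is at most $n^{-1/3}$ for large $n$. By the
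second inequality in \eqref{eq:info}, its probability under the joint law is at most
$3(I(x;y)+1)/\ln n$. Under the joint law $[x,y]=0$ almost surely, so
$\Exp N/n\leq1/\ln n+\Prob(E)$.
\end{proof}

\subsection{Entropy of a measure on a flat}

By a {\it flat} we mean the affine hull of a non-empty subset of $\A$. There are finitely many
flats. A bar denotes the image of a point, set or measure under the interchange of the two
coordinates of $\R^2$.

For $a\in\Omega$ let $\ell(a):=-\ln q(a)$, so that $\ell(a)\geq\ln(1/\beta)>0$. For $z\in\A$ and a
subspace $U\subset\R^2$ define
$$
\psi(z):=\frac{\ell(z^1)+\ell(z^2)}2,\qquad
\varphi_U(z):=\begin{cases}0,&U=\{0\},\\ \ell(z^1),&U=\R\times\{0\},\\
\ell(z^2),&U=\{0\}\times\R,\\ \psi(z),&\mbox{$U$ is any other line},\\ 2\psi(z),&U=\R^2.\end{cases}
$$
If $U$ is a line, then $U^\perp=\overline U$. It follows that
\begin{equation}\label{eq:phi}
\varphi_U+\varphi_{U'}=2\psi\ \mbox{ if }U'=U^\perp,\qquad
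\varphi_U+\varphi_{U'}\leq2\psi-\ln(1/\beta)\ \mbox{ if }U'\subsetneq U^\perp.
\end{equation}

For a flat $F$ parallel to $U$, let $g_F$ be the measure on $F\cap\A$ given by
$g_F(z):=e^{-\varphi_U(z)}$. Its mass is at most one. Indeed, the mass equals one unless $F$ is a
line not parallel to an axis, and in that case it is $\sum_{z\in F}\sqrt{q(z^1)q(z^2)}\leq1$ by the
Cauchy--Schwarz inequality. Different flats give different measures, and
$\overline{g_F}=g_{\overline F}$.

We will need the case of equality. For $F=\{z^1-z^2=t\}$ it means that $q(a)=q(a-t)$ for all
$a\in\R$, and for $F=\{z^1+z^2=t\}$ it means that $q(a)=q(t-a)$ for all $a\in\R$. Hence, with
$t_0:=\min\Omega+\max\Omega$,
\begin{equation}\label{eq:lines}
\begin{gathered}
\mbox{if $F$ is a line of slope $\pm1$ and $g_F$ has mass one,}\\
\mbox{then $F=\{z^1=z^2\}$ or $F=\{z^1+z^2=t_0\}$.}
\end{gathered}
\end{equation}

For a probability measure $\alpha$ on $\A$ put
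$$
G(\alpha):=\sum_z\alpha(z)\varphi_{U(\alpha)}(z)-H(\alpha).
$$
This functional depends on $n$ through the threshold $\eta$.

\begin{lemma}\label{l:gibbs}
For every $\varepsilon>0$ there is $\tau>0$ such that, for all large $n$ and all $\alpha$, we have
$G(\alpha)\geq-\varepsilon$, and $G(\alpha)\leq\tau$ implies
$\|\alpha-g_{F(\alpha)}\|_1\leq\varepsilon$.
\end{lemma}

\begin{proof}
Take any sequence of measures $\alpha_n$ with $n\to\infty$. After passing to a subsequence, we may
assume that $F(\alpha_n)=F$ is constant and $\alpha_n\to\alpha$. Since $\eta\to0$, the limit is
supported on $F$, and $G(\alpha_n)\to\sum_{z\in F}\alpha(z)\ln(\alpha(z)/g_F(z))$. As $g_F$ has mass
at most one, this sum is non-negative, and it vanishes only if $\alpha=g_F$. So neither assertion
admits a sequence of counterexamples.
\end{proof}

\subsection{Large families of normal matrices}

The next proposition shows that in any family of normal matrices which is about as likely as the
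symmetric ones, one of the parts $S,K$ can be fixed at a negligible cost.

\begin{prop}\label{p:stab}
Let $n$ run through an infinite set of integers, and let $\Event_n$ be sets of normal matrices with
$\Prob\{M_n\in\Event_n\}\geq e^{-o(n^2)}\pi_n$. Then there are non-random matrices $X_n$ such that
$$
\max\big(\Prob\{M_n\in\Event_n,\ K=X_n\},\ \Prob\{M_n\in\Event_n,\ S=X_n\}\big)\geq e^{-o(n^2)}\pi_n.
$$
\end{prop}

\begin{proof}
{\it Step 1. Weak dependence.} Condition $M_n$ on $\Event_n$, and let
$m:=\lceil n/\sqrt{\ln n}\rceil$. For any indices $i,j_1,\dots,j_m$, the chain rule gives
$$
\sum_{t=1}^mI(Z_i;Z_{j_t}\mid Z_{j_1},\dots,Z_{j_{t-1}})\leq H(Z_i)\leq2n\ln|\Omega|.
$$
Averaging over all the indices, we find $t\leq m$ and $j_1,\dots,j_{t-1}$ such that
$$
\frac1{n^2}\sum_{i,j}I(Z_i;Z_j\mid Z_{j_1},\dots,Z_{j_{t-1}})\leq\frac{2n\ln|\Omega|}m.
$$
The left side is an expectation over the values of $(Z_{j_1},\dots,Z_{j_{t-1}})$. By Markov's
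inequality, the values at which the bound is exceeded by a factor of at most two have total
probability at least $1/2$. There are at most $|\Omega|^{2nm}=e^{o(n^2)}$ of them. Fixing the most
probable one, we obtain a set $\Event'\subset\Event_n$ with
\begin{equation}\label{eq:large}
P':=\Prob\{M_n\in\Event'\}\geq e^{-o(n^2)}\kappa^{n^2/2},
\end{equation}
such that, conditioned on $\Event'$, we have $n^{-2}\sum_{i,j}I(Z_i;Z_j)=O(\sqrt{\ln n})$.

From now on, $M$ has the law of $M_n$ conditioned on $\Event'$, and the vectors $Z_i$ are formed
from $M$. Write
$$
\alpha^\pm_{ik}:=\alpha_k^\pm(Z_i),\qquad F^\pm_{ik}:=F(\alpha^\pm_{ik}),\qquad
U^\pm_{ik}:=U(\alpha_{ik}^\pm).
$$
We say that a statement holds {\it typically} if it has probability $1-o(1)$ when the indices in it
are chosen uniformly from $[n]$, independently of each other and of $M$. The points which are not
likely have total mass at most $|\A|\eta$, so
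\begin{equation}\label{eq:in}
Z_{ik}\in F^+_{ik}\cap F^-_{ik}\quad\mbox{typically}.
\end{equation}

\smallskip\noindent
{\it Step 2. Orthogonality.} Since $[Z_i,Z_j]=0$ for all $i,j$, Theorem~\ref{th:orth} gives
\begin{equation}\label{eq:ij}
U^+_{ik}\perp U^-_{jk}\quad\mbox{typically}.
\end{equation}
We claim that the same holds with $j=i$. Fix subspaces $U\not\perp U'$, each parallel to a flat.
For given $M$ and $k$, let $f$ be the fraction of indices $i$ with $U^+_{ik}=U$, and let $f'$ be the
fraction with $U^-_{ik}=U'$. By \eqref{eq:ij}, the mean of $ff'$ over $M$ and $k$ is $o(1)$. The
fraction of $i$ with both properties is at most $\min(f,f')\leq\sqrt{ff'}$, so its mean is $o(1)$
too. There are boundedly many pairs $(U,U')$. Thus
\begin{equation}\label{eq:ii}
U^+_{ik}\perp U^-_{ik}\quad\mbox{typically}.
\end{equation}

\smallskip\noindent
{\it Step 3. Three entropy inequalities.} Set
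$$
\Psi:=\sum_{i,k}\Exp\,\psi(Z_{ik}),\qquad
\Phi:=\frac12\sum_{i,k}\Exp\big(\varphi_{U^+_{ik}}(Z_{ik})+\varphi_{U^-_{ik}}(Z_{ik})\big),
$$
and
$$
\Delta_1:=\sum_iH(Z_i)-2H(M),\qquad\Delta_2:=\Phi-\sum_iH(Z_i),\qquad\Delta_3:=\Psi-\Phi.
$$
We have $\psi(Z_{ik})=\ln\kappa-\ln p(M_{ik})-\ln p(M_{ki})$ and
$H(M)=\ln P'-\sum_{i,k}\Exp\ln p(M_{ik})$. Together with \eqref{eq:large}, this gives
\begin{equation}\label{eq:sum}
\Delta_1+\Delta_2+\Delta_3=\Psi-2H(M)=n^2\ln\kappa-2\ln P'\leq o(n^2).
\end{equation}
We now bound each term from below.

Reveal the diagonal of $M$, and then the pairs $Z_{ik}$, $i<k$, in lexicographic order. Let
$\alpha^*_{ik}$ be the conditional law of $Z_{ik}$ given everything revealed before it. Then
$H(M)\leq n\ln|\Omega|+\sum_{i<k}\Exp H(\alpha^*_{ik})$. By the time $Z_{ik}$ is revealed, we know
$Z_{ij}$ for all $j<k$ and $Z_{kj}$ for all $j<i$. Also $Z_{ki}=\overline{Z_{ik}}$ and
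$H(Z_i)=\sum_k\Exp H(\alpha^+_{ik})$. So \eqref{eq:nested} gives the following form of Shearer's
inequality:
\begin{equation}\label{eq:d1}
\Delta_1\geq\sum_{i<k}\Exp\Big(D\big(\alpha^*_{ik}\,\|\,\alpha^+_{ik}\big)
+D\big(\alpha^*_{ik}\,\|\,\overline{\alpha^+_{ki}}\big)\Big)-2n\ln|\Omega|.
\end{equation}
Next, expand $H(Z_i)$ by the chain rule in both directions. The subspace $U^\pm_{ik}$ is determined
by the variables on which $\alpha^\pm_{ik}$ is conditioned. Hence, by Lemma~\ref{l:gibbs},
\begin{equation}\label{eq:d2}
\Delta_2=\frac12\sum_{i,k}\Exp\big(G(\alpha^+_{ik})+G(\alpha^-_{ik})\big)\geq-o(n^2).
\end{equation}
Finally, the functions $\varphi_U$ are uniformly bounded, so \eqref{eq:phi} and \eqref{eq:ii} give
$\Delta_3\geq-o(n^2)$.

By \eqref{eq:sum}, each of $\Delta_1,\Delta_2,\Delta_3$ is therefore $o(n^2)$.

\smallskip\noindent
{\it Step 4. Near equality.} Since $\Delta_3=o(n^2)$, relations \eqref{eq:phi} and \eqref{eq:ii}
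imply
\begin{equation}\label{eq:dual}
U^-_{ik}=(U^+_{ik})^\perp\quad\mbox{typically}.
\end{equation}
Since $\Delta_2=o(n^2)$ and $G\geq-o(1)$ uniformly, \eqref{eq:d2} shows that $G(\alpha^+_{ik})\to0$
in probability, for random $i,k$. By Lemma~\ref{l:gibbs},
$\|\alpha^+_{ik}-g_{F^+_{ik}}\|_1\to0$ in probability. Since $\Delta_1=o(n^2)$, relation
\eqref{eq:d1} and Pinsker's inequality show that
$\|\alpha^+_{ik}-\overline{\alpha^+_{ki}}\|_1\to0$ in probability. The measures $g_F$ are distinct
and form a finite set which does not depend on $n$. We conclude that
\begin{equation}\label{eq:swap}
g_{F^+_{ik}}\mbox{ has mass one}\quad\mbox{and}\quad F^+_{ik}=\overline{F^+_{ki}}
\quad\mbox{typically}.
\end{equation}

By \eqref{eq:ij} and \eqref{eq:dual}, typically $U^+_{ik}\subset(U^-_{jk})^\perp=U^+_{jk}$.
Exchanging $i$ and $j$, we see that typically $U^+_{ik}=U^+_{jk}$. In view of \eqref{eq:swap},
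$$
U^+_{ik}=U^+_{lk}=\overline{U^+_{kl}}=\overline{U^+_{jl}}\quad\mbox{typically}.
$$
Thus the subspaces at two independent positions are typically mirror images of each other.
Comparing both with the subspace at a third independent position, we find that they are also
typically equal. Choosing the best position $(j,l)$ for each value of $M$, we get a subspace $U_M$
depending only on $M$ such that
$$
U^+_{ik}=U_M=\overline{U_M}\quad\mbox{typically}.
$$

\smallskip\noindent
{\it Step 5. Conclusion.} The subspaces equal to their mirror images are the two lines of slope
$\pm1$, the zero subspace, and $\R^2$. Combine \eqref{eq:lines}, \eqref{eq:in}, \eqref{eq:dual} and
\eqref{eq:swap}, and apply Markov's inequality. We obtain $\varepsilon_n\to0$ such that, with
probability at least $1/2$, one of the following four relations holds for all but
$\varepsilon_nn^2$ pairs $(i,k)$:
$$
\mbox{(a) }M_{ik}=M_{ki},\qquad\mbox{(b) }M_{ik}+M_{ki}=t_0,\qquad
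\mbox{(c) }F^+_{ik}=\{Z_{ik}\},\qquad\mbox{(d) }F^-_{ik}=\{Z_{ik}\}.
$$
Record which relation holds, the exceptional pairs, and the values of $Z_{ik}$ at these pairs. There
are $e^{o(n^2)}$ possible records. In case (a) the record determines $K$, and in case (b) it
determines $S$. In case (c) it determines $M$: the flat $F^+_{ik}$ is a fixed function of
$Z_{i1},\dots,Z_{i,k-1}$, so each $Z_i$ can be recovered from left to right. In case (d) each $Z_i$
can be recovered from right to left. Some record has probability at least $e^{-o(n^2)}$, and
\eqref{eq:large} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{th:unstr}}

Let $\Event_n$ be the set of normal matrices with $r(S)>\delta n$ and $r(K)>\delta n$. If the
theorem fails, then $\Prob\{M_n\in\Event_n\}\geq e^{-o(n^2)}\pi_n$ along an infinite sequence of
$n$. By Proposition~\ref{p:stab}, a lower bound of the same form remains true after fixing the value
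of $K$ or of $S$. This value $X_n$ must satisfy $r(X_n)>\delta n$. But then \eqref{eq:fix} and
Lemma~\ref{l:high} bound the same probability from above by $\beta^{\delta n^2/4}\pi_n$, a
contradiction. \qed

\section{Structured matrices}\label{s:str}

In this section we prove Theorem~\ref{th:str}.

\subsection{Splitting the columns into blocks}

Let $\Omega':=\{(a\pm a')/2:\ a,a'\in\Omega\}$. This set contains all entries of $S$ and $K$. Fix
$\gamma>0$, and take $L=L(\gamma)$ from Lemma~\ref{l:anti}(ii).

Let $X$ be a symmetric or skew-symmetric $n\times n$ matrix with entries in $\Omega'$, such that
$1\leq r(X)\leq n/(2L+2)$. Put $X^\circ:=X$ in the skew-symmetric case. In the symmetric case put
$X^\circ:=X-\lambda\,\Id$, where $\lambda$ attains the minimum in the definition of $r(X)$.

Choose sets $J_1,\dots,J_L\subset[n]$ successively, by any fixed rule, so that $J_l$ indexes a basis
of the span of the columns of $X^\circ$ outside $J_1\cup\dots\cup J_{l-1}$, and is disjoint from
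that union. Write
$$
r:=|J_1|=r(X),\qquad r':=|J_L|,\qquad J:=J_1\cup\dots\cup J_L.
$$
We call $(r,r')$ the {\it type} of $X$. The sizes of the blocks do not increase, so $|J|\leq Lr$.
The columns outside $J$ span a space of dimension at most $r'$. In particular,
\begin{equation}\label{eq:support}
\mbox{if $r'=0$, then $X^\circ$ has at most $Lr$ non-zero rows.}
\end{equation}

\subsection{Individual probabilities}

\begin{lemma}\label{l:individual}
If $X$ has type $(r,r')$, then $w_X\{Y:XY=YX\}\leq\beta^{rn/4}\gamma^{r'n/4}$.
\end{lemma}

\begin{proof}
Denote the $j$-th columns of $X^\circ$ and $Y$ by $X^\circ_j$ and $Y_j$. Choose
$J'\subset[n]\setminus J$ with $|J'|\leq r$ so that the columns $X^\circ_l$, $l\in J'$, span all
columns outside $J$. Let $T:=[n]\setminus(J\cup J')$. Then $|T|\geq n-(L+1)r\geq n/2$, and for
$j\in T$ we can write $X^\circ_j=\sum_{l\in J'}c_{jl}X^\circ_l$.

If $Y$ commutes with $X$, then $X^\circ Y_j=YX^\circ_j$ for every $j$. Consequently,
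\begin{equation}\label{eq:system}
X^\circ Y_j=\sum_{l\in J'}c_{jl}\,X^\circ Y_l,\qquad j\in T.
\end{equation}
Fix all entries of $Y$ except those of $Y[J,T]$ and their mirror images in $Y[T,J]$. The columns
$Y_l$, $l\in J'$, are then fixed. For each $j\in T$, equation \eqref{eq:system} prescribes the value
of $\sum_{k\in J}Y_{kj}X^\circ_k$, and different $j$ involve disjoint sets of free entries.

The vectors $X^\circ_k$, $k\in J$, have rank $r$ and contain $L$ disjoint independent sets of size
$r'$. By Lemma~\ref{l:anti}, the solutions of each equation have measure at most
$\min(\beta^r,\gamma^{r'})\leq\beta^{r/2}\gamma^{r'/2}$, and also at most one. Multiply these
bounds over $j\in T$, and integrate over the fixed entries, whose total mass is at most one.
\end{proof}

\subsection{Cardinality estimates}

\begin{lemma}\label{l:card}
The number of matrices of type $(r,r')$ is at most
$$
|\Omega'|^{r'n}\exp\big(CLr(r+\ln n)\big),
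$$
where $C$ depends only on $\Omega$.
\end{lemma}

\begin{proof}
If $I$ and $I'$ index a basis of the rows and a basis of the columns of a matrix $V$, then $V[I,I']$
is invertible, and $V$ is determined by these rows and columns:
$$
V=V[\,\cdot\,,I']\;V[I,I']^{-1}\,V[I,\,\cdot\,].
$$
Since $(X^\circ)^\top=\pm X^\circ$, the set $J_1$ indexes a basis of the rows of $X^\circ$ as well as
of its columns. So $X$ is determined by the sign, the number $\lambda$ in the symmetric case, the set
$J_1$, and the rows of $X^\circ$ indexed by $J_1$.

In the symmetric case, all minors of $X-\lambda\,\Id$ of order $r+1$ vanish. Hence $\lambda$ is an
eigenvalue of the upper left $(r+1)\times(r+1)$ block of $X$, and has at most
$(r+1)|\Omega'|^{(r+1)^2}$ possible values. There are at most $(n+1)^{(L+1)r}$ choices of $J_1$ and
$J$. Given these and $\lambda$, there are at most $|\Omega'|^{Lr^2}$ choices of $X^\circ[J_1,J]$.

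The remaining part $X^\circ[J_1,J^c]$ has entries in $\Omega'$ and rank at most $r'$. It is
determined by the positions and the entries of at most $r'$ of its rows and at most $r'$ of its
columns. This leaves at most $(n+1)^{2r'}|\Omega'|^{r'n+r'r}$ choices. Since $r'\leq r$ and
$r\geq1$, the product of all these bounds has the required form.
\end{proof}

\subsection{Proof of Theorem~\ref{th:str}}

We choose the parameters in the following order. Take $\gamma>0$ with
$|\Omega'|\gamma^{1/4}\leq e^{-R}$, and let $L=L(\gamma)$. Take $0<\delta\leq1/(2L+2)$ with
$CL\delta\leq\frac1{16}\ln(1/\beta)$, where $C$ is from Lemma~\ref{l:card}. Take an integer $r_0$
with $\beta^{r_0/8}\leq e^{-R}$, and set $s:=Lr_0$.

For large $n$ and $r\leq\delta n$ we have $CL(r+\ln n)\leq\frac n8\ln(1/\beta)$. By \eqref{eq:fix}
and Lemmas~\ref{l:individual} and~\ref{l:card}, for $1\leq r\leq\delta n$ and $0\leq r'\leq r$,
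$$
\Prob\big\{\mbox{$M_n$ is normal, and $S$ or $K$ has type $(r,r')$}\big\}
\leq\beta^{rn/8}e^{-Rr'n}\,\pi_n.
$$
If $r(S)=0$ or $r(K)=0$, then $M_n$ is $s$-local. By \eqref{eq:support}, the same is true if $S$ or
$K$ has type $(r,0)$ with $r\leq r_0$. The other types contribute at most
$$
\pi_n\Big(\sum_{r>r_0}\beta^{rn/8}+e^{-Rn}\sum_{r\geq1}r\,\beta^{rn/8}\Big)=o(e^{-Rn})\,\pi_n.
$$
This proves the theorem. \qed

\section{Proof of the main theorems}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Take $\delta$ and $s$ from Theorem~\ref{th:str}, applied with $R+1$, and then apply
Theorem~\ref{th:unstr} with this $\delta$. The probability that $M_n$ is normal and not $s$-local
is at most $(e^{-(R+1)n}+e^{-cn^2})\pi_n$, which proves the first assertion.

The expansion follows from Lemma~\ref{l:local}. Indeed, apart from the leading $1$, the sums
$\Sigma_1$ and $\Sigma_2$ consist of finitely many terms, each of which is zero or a polynomial in
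$n$ times the $n$-th power of a number in $(0,\beta]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The first assertion follows from Theorem~\ref{th:local} with $R=1$.

Now let $\xi$ be a random sign, so that $\kappa=\beta=1/2$ and $q$ is uniform on $\{-1,1\}$. Apply
Theorem~\ref{th:local} with $R=\ln5$. It remains to find the terms of Lemma~\ref{l:local} whose base
is at least $1/4$. The terms without a block $A$ give $1+2\cdot2^{-n}$.

We first describe when $\rho(X)=2^{-r}$ for a matrix $X$ of rank $r$. On $\ker X$, some $r$
coordinates are linear forms in the others. Equality means that each of these forms takes only the
values $\pm1$ on the discrete cube. If $\sum_ja_jx_j$ is such a form, then
$\sum_ja_j^2=\sum_j|a_j|=1$, so the form is a single coordinate up to sign.

\smallskip\noindent
{\it Terms of $\Sigma_2$.} Let $X=\frac12(A+A^\top)-\lambda\,\Id$, where $\lambda=\pm1$. The base is
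$\rho(X)/2$, and it reaches $1/4$ only if $\rank X=1$ and $\rho(X)=1/2$. As $X$ has no zero row, this
forces $t=2$ and $X=a\,uu^\top$ with $u=(1,\pm1)^\top$ and $a\neq0$. The off-diagonal entry of $X$
lies in $\{0,\pm1\}$, so $a=\pm1$. But then $A_{11}=\lambda+a$ is even, which is impossible.

\smallskip\noindent
{\it Terms of $\Sigma_1$.} Let $X=\frac12(A-A^\top)$ and $Y=\frac12(A+A^\top)$. We have
$\rank X\geq2$, so the base $\rho(X)$ is at most $1/4$. In the case of equality, $\rank X=2$ and,
as $X$ has no zero row, there are two possibilities.

In the first, $t=3$ and $\ker X$ is spanned by a vector of signs. This happens exactly when all
off-diagonal entries of $X$ are $\pm1$, which gives $8$ matrices $X$. Then $Y$ is diagonal. It has to
preserve $\ker X$, so $Y=\pm\Id$. There are $16$ matrices $A$, and they contribute
$$
\binom n3\cdot2^3\cdot16\cdot2^{-9}\cdot4^{-(n-3)}=16\binom n3\,4^{-n}.
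$$

In the second, $t=4$ and, after a permutation of the indices, $X=\pm(uv^\top-vu^\top)$, where
$u=e_1+\sigma e_2$, $v=e_3+\sigma'e_4$ and $\sigma,\sigma'\in\{-1,1\}$. There are $3$ ways to split
the indices into two pairs, so there are $3\cdot4\cdot2=24$ matrices $X$. The matrix $Y$ then consists
of two symmetric $2\times2$ diagonal blocks of signs. It commutes with $X$ if and only if $u$ and
$v$ are eigenvectors of $Y$ with a common eigenvalue, that is,
$$
Y_{11}=Y_{22},\qquad Y_{33}=Y_{44},\qquad Y_{11}+\sigma Y_{12}=Y_{33}+\sigma'Y_{34}.
$$
This system has $1+4+1=6$ solutions. There are $144$ matrices $A$, and they contribute
$$
\binom n4\cdot2^6\cdot144\cdot2^{-16}\cdot4^{-(n-4)}=36\binom n4\,4^{-n}.
$$

The finitely many remaining terms have bases less than $1/4$. Together with the error $O(5^{-n})$,
they are $O(\theta^n)$ for some $\theta<1/4$.
\end{proof}

\section{Open questions}\label{s:open}

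We have assumed that the law of the entries does not depend on $n$, and some assumption of this
kind is necessary. For $0/1$ entries with mean $p_n=n^{-1/2}$, the probability of symmetry is
$(1-p_n)^{n^2-n}e^{O(n)}$. The probability of being a permutation matrix is
$n!\,p_n^n(1-p_n)^{n^2-n}$, which is much larger, and permutation matrices are normal.

\begin{Problem}[Normality of sparse Bernoulli matrices]
Let $M_n$ have independent Bernoulli($p_n$) entries, where $n^{-1/2}\leq p_n\leq1/2$. Determine for
which sequences $p_n$
$$
\Prob\{\mbox{$M_n$ is normal}\}=(1+o(1))\,\Prob\{\mbox{$M_n$ is symmetric}\}.
$$
\end{Problem}

The finiteness of the support was used both in the entropy estimates of Section~\ref{s:unstr} and
in the counting of Section~\ref{s:str}. We do not know whether it is needed for the result.

\begin{Problem}[Infinitely many atoms]
Does the first assertion of Theorem~\ref{th:main} hold for every non-constant real random variable
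with at least one atom?
\end{Problem}

\end{document}
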